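\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calY}{\mathcal{Y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tw}{tw}
\renewcommand{\phi}{\varphi}
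\renewcommand{\epsilon}{\varepsilon}

\title[The conjugacy problem in Artin--Tits groups]{Artin--Tits groups, flats in the Deligne complex, and the conjugacy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Artin--Tits group of finite rank has solvable conjugacy problem. The proof starts from the Dunkl metrics on the complement of a finite Coxeter arrangement, which we show are related by a contracting flow. The flow implies that the Deligne complex is $\mathrm{CAT}(0)$, that its geodesics are computable, and that its flat planes have a rigid local structure. Combining this structure with the Garside lattices of the spherical parabolic subgroups, we show that the centralizer of any element acts cocompactly on its minimal displacement set. The quotient is described by a finite computable set, which is a complete conjugacy invariant.
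\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Dehn's word and conjugacy problems have a geometric solution in every Coxeter group $W$: the group acts properly and cocompactly on the Davis complex, which is $\mathrm{CAT}(0)$ by a theorem of Moussong \cite{Mou}. For the Artin--Tits group $\B$ of $W$, both problems have been much harder.

When $W$ is finite, they were solved by Garside \cite{Gar}, Brieskorn--Saito \cite{BS} and Deligne \cite{Del}, using the lattice structure of the positive monoid. Licata and Queffelec \cite{LQ} recovered the Garside structures of type ADE from the action on the categorified root lattice. That action exists in every type, and part of their motivation was the absence of algorithms in general. Recent preprints of OpenAI use a version of it to prove the $K(\pi,1)$ conjecture \cite{OAI1}, and announce a solution of the word problem (see the introduction of \cite{OB}). Another one exhibits an Artin--Tits group with no proper cocompact action on a $\mathrm{CAT}(0)$ space \cite{OAI2}, so that the solution of the conjugacy problem in $W$ cannot simply be imitated in $\B$.

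For infinite $W$, the conjugacy problem has been solved in particular families, including groups of extra-large and large type \cite{AS,App}, two-dimensional groups \cite{HO19}, and groups of FC type \cite{HO21}. Our goal is to solve it in general.

\begin{theorem*}
Every Artin--Tits group of finite rank has solvable conjugacy problem.
\end{theorem*}

This is Theorem \ref{thm:main}. We obtain an algorithm for each group, with no estimate on its running time. The proof does not use the preprints just mentioned.

We work with the Deligne complex $\D$, on which $\B$ acts cocompactly with spherical parabolic stabilizers. Charney and Davis \cite{CD} conjectured that its Moussong metric is $\mathrm{CAT}(0)$, and Allcock \cite{All} formulated a stronger conjecture about branched covers of $\C^n$. Partial results appear in \cite{CD,Cha04,GH,PP16,PP26}. We need both statements, and prove them in Theorem \ref{thm:cat}. The proof deforms the Euclidean metric through the Dunkl metrics of Couwenberg--Heckman--Looijenga \cite{CHL} and applies Bowditch's theory of short loops \cite{Bow}.

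Non-positive curvature alone does not solve the conjugacy problem, because $\D$ is not locally finite. Two axes of an element $\beta$ bound a flat strip, but the words that one reads along the intermediate axes could become arbitrarily long. The main geometric result, Theorem \ref{thm:finite}, excludes this: \emph{the centralizer of $\beta$ acts cocompactly on $\Min(\beta)\subset\D$}. Its proof rests on Theorem \ref{thm:plane}, which says that a flat plane through the apex of a spherical Deligne cone is \emph{layered}. In type $A$, this means that the strands fall into two groups, one of which always passes over the other. Layers are thus relatives of the Mikado braids which appear in \cite{DG} and \cite{LQ}.

The paper is organized as follows.
\begin{itemize}
\item Section \ref{sec:prelim} collects preliminaries on residues, Garside lattices, Deligne complexes and layers.
\item In Section \ref{sec:dunkl} we construct the contracting flow and prove Theorem \ref{thm:cat}.
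\item In Section \ref{sec:flats} we use the flow to describe flat planes.
\item Section \ref{sec:half} is the core of the argument. It bounds the complexity of the axes in a periodic flat half-plane.
\item In Section \ref{sec:effective} we show that the local geometry of $\D$ is computable.
\item Section \ref{sec:conj} contains the finiteness theorem and the algorithm.
\end{itemize}

\section{Artin--Tits groups and Deligne complexes}\label{sec:prelim}

\subsection{Residues and retractions}

Fix a Coxeter graph with a vertex set $I$ of $n$ elements. Let $W$ be its Coxeter group, $\B=\langle\sigma_i\rangle_{i\in I}$ its Artin--Tits group, and $a\mapsto\bar a$ the projection $\B\to W$. A subset $T\subset I$ is \emph{spherical} if $W_T$ is finite. The subgroup $\B_T$ is the Artin--Tits group of $T$, and $\B_T\cap\B_{T'}=\B_{T\cap T'}$ \cite{vdL}. In this paper, \emph{parabolic subgroup} always means a conjugate of $\B_T$ or $W_T$ with $T$ spherical.

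We call the elements of $\B$ \emph{chambers}, and write $|a|$ for word length and $\dist$ for the word metric. A \emph{residue} is a coset $a\B_T$ with $T$ spherical. Its \emph{shadow} is $\bar aW_T\bar a^{-1}$, the image in $W$ of its stabilizer.

A parabolic subgroup $U\subset W$ has canonical Coxeter generators, and so has an Artin--Tits group $\B_U$. Label the directed edge from $a$ to $a\sigma_i$ in the Cayley graph by the reflection $\bar a\bar\sigma_i\bar a^{-1}$. Take a path from $1$ to $a$, and erase the edges whose labels are not in $U$. The remaining labels and directions describe a path from $1$ in the Cayley graph of $\B_U$, whose endpoint we call $\pi_U(a)$. It does not depend on the path, because a dihedral parabolic subgroup has none, one or all of its reflections in $U$. This construction comes from \cite{GP,CP}; see also \cite{BP}. It has the following properties.
\begin{itemize}
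\item The map $\pi_U$ is $1$-Lipschitz, and $\pi_{U'}\pi_U=\pi_{U'}$ for $U'\subset U$.
\item It maps a residue with shadow $U'$ onto a residue with shadow $U\cap U'$. If $U'\subset U$, it does so by an isomorphism of directed graphs.
\item Left multiplication by $\beta\in\B$ descends to an isomorphism of directed graphs $\B_U\to\B_{\bar\beta U\bar\beta^{-1}}$. If $\bar\beta$ normalizes $U$, this is a left translation composed with a diagram automorphism.
\end{itemize}
Let $R'\subset R$ be residues, with $R'$ of shadow $U'$. The \emph{retraction} $R\to R'$ is the unique map which preserves $\pi_{U'}$. It is $1$-Lipschitz and $\Stab(R')$-equivariant. If a residue $Z\subset R$ meets $R'$, its image is $Z\cap R'$.

\subsection{Garside structures}

Suppose that $W$ is finite. Then $\B$ is a lattice for left divisibility, and residues are sublattices closed under taking intervals \cite{BS,Del}. Let $\Delta$ be the Garside element. Right multiplication by $\Delta^2$ is a lattice automorphism, so meets and joins are Lipschitz. Hence the median
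\[
\mathrm{med}(a,b,c)=(a\wedge b)\vee(b\wedge c)\vee(c\wedge a)
\]
is Lipschitz, and it lies in every residue which contains two of $a,b,c$. This gives a coarse Helly property, in the spirit of \cite{HO21}.

\begin{lemma}\label{lem:helly}
Let $U,U_1,\dots,U_m$ be parabolic subgroups of a fixed Coxeter group. For each $k$, let $\iota_k$ be an isomorphism of directed graphs from $\B_U$ onto a residue of $\B_{U_k}$, and let $R_k\subset\B_{U_k}$ be a residue. Suppose that any two of the conditions $\dist(\iota_k\phi,R_k)\le L$ have a common solution $\phi\in\B_U$. Then all of them have a common solution, once $L$ is multiplied by a constant computable from $m$.
\end{lemma}

\begin{proof}
If two chambers satisfy a condition, their median with any third chamber satisfies it up to a fixed factor. For $m\geq 3$, use induction to solve the three systems obtained by omitting the first, the second and the third condition. Then take the median of the three solutions.
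\end{proof}

We also use three known facts about spherical Artin--Tits groups.
\begin{itemize}
\item[(G1)] The intersection of two parabolic subgroups is a parabolic subgroup of each of them \cite{CGGW,BP}. In particular, a strict inclusion of parabolic subgroups lowers the rank.
\item[(G2)] One can decide whether two cosets of parabolic subgroups meet, and compute their intersection as such a coset. Indeed, the sets $a\B_Tb$ are effectively rational for the biautomatic structure of \cite{Cha95}, so one can intersect them and test equality \cite{GS}. The parabolic subgroup of (G1) is then found by enumeration.
\item[(G3)] If $\Z$ acts on $\B$ by a diagram automorphism, then $\B\rtimes\Z$ is a Garside group \cite{Lee}, and so has solvable conjugacy problem \cite{Pic}.
\end{itemize}

\subsection{Three complexes}\label{subsec:complexes}

We refer to \cite{BH} for metric geometry. Let $K$ be the fundamental chamber of the Davis complex of $W$, with a Moussong metric having algebraic edge lengths. A point $x\in K$ has stabilizer $W_{T(x)}$. The \emph{Deligne complex} \cite{CD} is the simply connected space
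\[
\D=(\B\times K)/\!\sim,\qquad (a,x)\sim(b,x)\iff a^{-1}b\in\B_{T(x)}.
\]
For $x\in\D$, the chambers $a$ with $x\in aK$ form a residue $R(x)$. We call its shadow the shadow of $x$.

Now let $U$ be a finite Coxeter group, with reflection representation $V_\R$ and closed chamber $C$. Replacing $K$ by $C$ in the definition gives the \emph{Deligne cone} $\calD=\calD_U$. Put $V=V_\R\otimes\C$, and let $M\subset V$ be the complement of the mirrors. We write $X=X_U$ for the metric completion of the universal cover $\tilde M$. The group $\B_U=\pi_1(M/U)$ acts on it. Both $\calD$ and $X$ are Euclidean cones, with apex $0$, and both split as products over the irreducible factors of $U$. For a parabolic subgroup $U'\subset U$, orthogonal projection lifts to $1$-Lipschitz maps $X_U\to X_{U'}$ and $\calD_U\to\calD_{U'}$. They induce $\pi_{U'}$ on chambers, and we use the same name for them.

A point $x\in\D$ with shadow $U$ has a neighbourhood isometric to a neighbourhood of the apex in
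\begin{equation}\label{eq:local}
K_x\times\calD_U .
\end{equation}
Here $K_x$ is a cone over a finite complex, on which $\Stab(x)$ acts trivially. It is $\mathrm{CAT}(0)$, since $K_x\times V_\R$ is a tangent cone of the Davis complex \cite{Mou}.

Triangulate $K$, and subdivide $V$ into the cones $wC+iw'C$. Then all three spaces are polyhedral complexes with finitely many shapes. By \cite[Chapter I.7]{BH}, they are complete and geodesic, and a geodesic of length $r$ meets $O(1+r)$ open cells. In $\calD$ and $X$ this number is bounded independently of $r$.

An \emph{itinerary} is a sequence $\tau=(Q_1,\dots,Q_m)$ of closed simplices of $K$. Let $\lambda_\tau(x,y)$ be the least length of a path in $K$ from $x$ to $y$ which visits them in order. This is a semialgebraic function. We say that $a$ \emph{realizes} $\tau$ if $a\in\Stab(Q_1)\cdots\Stab(Q_m)$. Then
\begin{equation}\label{eq:itin}
d(x,ay)=\min\{\lambda_\tau(x,y): a\text{ realizes }\tau\},
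\end{equation}
and it suffices to take $m=O(1+d(x,ay))$. Similar formulas hold in $\calD$ and, with chains of cells up to isometry, in $X$. So in all three spaces we have:
\begin{itemize}
\item[(F)] For a point $x$, a compact subset $Q$ of a closed cell and a number $r$, only finitely many of the functions $y\mapsto d(x,ay)$ on $Q$ are bounded by $r$.
\end{itemize}

The \emph{size} of a subset $E$ of $\D$ or $\calD$ is the least $L$ such that some chamber lies within distance $L$ of every residue $R(x)$ with $x\in E$.

\subsection{Layers}

The real chambers of $\tilde M$ define a $1$-Lipschitz map $\calD\to X$. The points of $\tilde M$ with regular real part form the disjoint tubes $a(C^\circ+iV_\R)$, for $a\in\B_U$. Two tubes which are adjacent along a wall of type $j$ differ by $\sigma_j^{\pm1}$. Put $\re(a(x+iy))=(a,x)\in\calD$. Let $\im$ be $\re$ precomposed with the lift of the rotation through $-\pi/2$. A generic path crosses one wall at a time, so these formulas extend to an equivariant $1$-Lipschitz map
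\[
(\re,\im)\colon X\to\calD\times\calD,
\]
which commutes with the maps $\pi_{U'}$. Since $\re$ is the identity on $\calD$, the map $\calD\to X$ is an isometric embedding. Its image is $\im^{-1}(0)$.

The \emph{layer} of $y\in\calD$ is $\calL(y)=\re(\im^{-1}(y))$.

\begin{lemma}\label{lem:layer}
Let $y\in\calD$ have shadow $J$, and let $x\in\calL(y)$.
\begin{enumerate}
\item $\calL(y)$ is a subcomplex. The map $\pi_J$ and orthogonal projection identify it isometrically and $\Stab(y)$-equivariantly with $\calD_J\times V_\R^J$. Likewise $\{y':x\in\calL(y')\}$ is a subcomplex isometric to such a product.
\item We have $\pi_{U'}x\in\calL(\pi_{U'}y)$ for every $U'$. If $y'$ is in the open star of $y$, then $x\in\calL(y')$ if and only if $\pi_Jx\in\calL(\pi_Jy')$.
\item For $f\in R(y)$, we have $\dist(f,R(x))\le\dist(\pi_Jf,R(\pi_Jx))+|\Delta|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O\subset V_\R$ be the image of the open star of $y$. The convex set $V_\R+iO$ meets only the mirrors of $J$. So the preimage of the open star under $\im$ is identified with an open subset of $X_J\times V^J$, in which $\im^{-1}(y)$ is $\calD_J\times V_\R^J$. On this set, $\re$ is $1$-Lipschitz and has a $1$-Lipschitz left inverse. Its image is unchanged when $y$ moves in its open face. Exchanging the roles of real and imaginary parts gives the rest of (1), and (2) is clear in these coordinates.

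If $y'$ is interior to a chamber $f'$, then $\calL(y')$ is a copy of $V_\R$ which contains $f'$, and its chambers lie within $|\Delta|$ of $f'$. By (2), it contains $x$ whenever $f'\in R(y)$ and $\pi_Jf'\in R(\pi_Jx)$. This proves (3).
\end{proof}

\section{Dunkl metrics and a contracting flow}\label{sec:dunkl}

\begin{theorem}\label{thm:cat}
The spaces $X_U$ and $\calD_U$ are $\mathrm{CAT}(0)$ for every finite Coxeter group $U$. The Deligne complex of every Artin--Tits group is $\mathrm{CAT}(0)$.
\end{theorem}

The proof occupies this section, and its ingredients will be used again later. Until its last paragraph, $W$ is finite and irreducible of rank $n$.

\subsection{Dunkl metrics}

Let $\alpha$ run over the unit positive roots, regarded also as linear forms, and put $P_\alpha v=\alpha(v)\alpha$. Then $\sum P_\alpha$ is the scalar $c$ equal to half the Coxeter number. For $z\in M$, put
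\[
\Omega=\sum_\alpha\frac{d\alpha}{\alpha}P_\alpha,\qquad v\circ w=\frac1c\,\Omega(v)w=\frac1c\sum_\alpha\frac{\alpha(v)\alpha(w)}{\alpha(z)}\,\alpha ,
\]
so that $z\circ v=v$. The Dunkl connection $\nabla=d-\kappa\Omega$ on $TM$ is flat and torsion-free. We use the parameter $s=c\kappa$, and a dot denotes $\partial/\partial s$.

We take the following result from \cite[Section 3, in particular Theorem 3.1]{CHL}. \emph{For $n\ge2$ there is a family $g=g_s$ of $W$-invariant $\nabla$-parallel Hermitian forms, real-analytic in $s\in[0,1]$, such that $g_0$ is the standard form, $g_s$ is positive definite for $s<1$, and $g_1$ is semidefinite with kernel $\C z$ at $z$.} For $n=1$ we take $g=|z|^{-2s}|dz|^2$.

For $s<1$, write $g(v,v)=|Fv|^2$, where $F$ is a solution of $dF=-\kappa F\Omega$ with unitary monodromy. Since $\nabla z=(1-s)\,\mathrm{id}$, the map $u=Fz/(1-s)$ is a local isometry, with $du=F$. Hence $(M,g)$ is a metric cone whose squared radius is
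\[
N=|u|^2=g(z,z)/(1-s)^2 .
\]
This function is homogeneous of degree $2-2s$. Its holomorphic derivatives along a constant vector $v$ satisfy
\begin{equation}\label{eq:derN}
\partial_vN=\frac{g(v,z)}{1-s},\qquad \partial_v\bar\partial_vN=g(v,v),\qquad\partial_v^2N=-\frac{s}{1-s}\,g(v\circ v,z).
\end{equation}
Let $X_s$ be the completion of $(\tilde M,g_s)$, so that $X_0=X$.

Let $p\neq0$ be a point of $V$. Its stabilizer is a product $W_p=\prod W_i$ of irreducible groups, and $V=L\oplus\bigoplus V_i$, where $L$ is the fixed space. The constant $c_i$ of $W_i$ is less than $c$. The \emph{stratum} of $p$ is the set of points with stabilizer $W_p$. The next lemma is a version with parameters of the local description in \cite[Section 2]{CHL}.

\begin{lemma}\label{lem:chart}
Near $p$ there is a $W_p$-equivariant holomorphic chart $(\zeta_0,\zeta_1,\dots)$ with values in $L\oplus\bigoplus V_i$, analytic in $\kappa\in[0,1/c]$, in which $\nabla$ is the product of the trivial connection on $L$ and the Dunkl connections of the $W_i$ with the same $\kappa$. For $s<1$ the metric is a product, and
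\[
N=|u_0|^2+\sum_{i\geq 1} N_i .
\]
Here $u_0$ is an isometric affine coordinate on the first factor, and $N_i$ is a positive multiple of the function $N$ of $W_i$.
\end{lemma}

\begin{proof}
Put $\zeta=z-p$. Write $\Omega=\Omega^p+\Omega'$, where $\Omega^p$ collects the roots vanishing at $p$, and put $P=\sum_{\alpha(p)=0}P_\alpha$. We solve $dH=\kappa(\Omega^pH-H\Omega)$ with $H(p)=1$. The radial part of this equation is
\[
\partial_\zeta H=\kappa[P,H]-\kappa H\Omega'(\zeta).
\]
The eigenvalues of $\kappa\,\mathrm{ad}P$ lie in $(-1,1)$. So it has a unique power series solution $H=\sum H_k$, which is convergent, equivariant and analytic in $\kappa$. By flatness, the error in the full equation satisfies the same radial equation. It has no term of degree zero, and so it vanishes.

Let $F^p$ be a fundamental solution for $\Omega^p$ which commutes with $P$. The forms $\theta_t=F^pH(t\zeta)\,d\zeta$ are closed. By homogeneity, $\partial_t\theta_t=d(F^ph_t)$, where
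\[
h_t=\sum_{k\ge1}kt^{k-1}(k+1-\kappa P)^{-1}H_k\,\zeta .
\]
The vector field $-H(t\zeta)^{-1}h_t$ is holomorphic, equivariant and of order two at $p$. Its flow pulls $\theta_1$ back to $\theta_0$, and this gives the chart.

For $\kappa>0$, a parallel endomorphism field of the product connection is $O(|\alpha|^{-\kappa})$ at a generic point of a mirror. So it extends holomorphically. The radial equation shows that it is constant, and it then commutes with the $P_\alpha$ in $\Omega^p$. Thus every parallel Hermitian form is a product as stated. Finally, $z/(1-s)$ differs from the radial field of the product by a parallel invariant field, which is tangent to the first factor. This gives the formula for $N$.
\end{proof}

The same argument with endomorphisms shows that $g$ is unique up to a scalar. By induction on the rank, $N$ extends continuously to $V$ and is comparable to $|z|^{2-2s}$.

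\begin{lemma}\label{lem:fields}
If $Z$ is a $W$-invariant holomorphic vector field near $0$, then $ZN=O(N)$. The estimate is uniform for bounded families of fields, and for $s$ in compact subsets of $[0,1)$.
\end{lemma}

\begin{proof}
Since $Z(0)=0$, the fields $Z(tz)/t$ form a bounded family. So it suffices to bound $ZN$ near a point $p\ne0$. In the chart at $p$, the $V_i$-component of $Z$ is a family of $W_i$-invariant fields, and we conclude by induction on the rank.
\end{proof}

\subsection{The main inequality}

\begin{prop}\label{prop:ineq}
For $0\le s<1$, we have $|g(v\circ v,z)|\le g(v,v)$.
\end{prop}

\begin{proof}
Equality holds for $n=1$. By continuity, we may assume that $n\geq 2$, that $s>0$, that $v\in M$, and that the line $z+tv$ meets the mirrors at distinct points $t_\alpha$. Put $w(t)=g_{z+tv}(v,v)$. This function is $O(|t-t_\alpha|^{-2\kappa})$ at $t_\alpha$ and $O(|t|^{-2s})$ at infinity.

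We first show that $(-\Delta)^{1-s}w\ge0$ away from the $t_\alpha$, where $\Delta$ here denotes the Laplacian. Since we may move $z$ along the line, it suffices to show that
\[
\lim_{r\to\infty}\int_{|t|>1/r}(w(0)-w(t))\,|t|^{2s-4}\,d^2t\ \ge0 .
\]
Put $x=1/t$, and restrict $F$ to the line $v+xz$. By homogeneity, the claim becomes
\begin{equation}\label{eq:area}
\int_{|x|<r}|Fv|^2\,d^2x\le\frac{\pi}{1-s}\,w(0)\,r^{2-2s}+o(1).
\end{equation}

Near infinity we have $F=x^{-s}(F_0+F_1/x+\cdots)$, with $|F_0v|^2=w(0)$. Cover the Riemann sphere by small discs. On each disc choose a primitive $f_j$ of $Fv$ which has the same local monodromy as $F$. At a finite singular point we integrate from that point, and at infinity we integrate term by term. The functions $F^*f_j$ are single-valued, and their differences are antiholomorphic. Since $H^1(\mathbb P^1,\mathcal O(-1))=0$, there are antiholomorphic functions $\chi_j$ on the discs, vanishing at infinity, such that the functions $F^*f_j+\chi_j$ agree on overlaps.

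Put $f=f_j+(F^*)^{-1}\chi_j$. This function is harmonic, with $\partial f=Fv$. The function $|f|^2$ is single-valued, and it is bounded near the finite singular points. It is therefore subharmonic on $\C$, with $\partial\bar\partial|f|^2\ge|Fv|^2$. At infinity,
\[
f=\sum_{k\ge0}a_kx^{1-s-k}+\sum_{k\ge1}b_k\bar x^{\,s-k},\qquad a_0=\frac{F_0v}{1-s}.
\]
The mean of $|f|^2$ on $|x|=r$ is thus $|a_0|^2r^{2-2s}$, plus a constant, plus negative powers of $r$. Green's formula now gives \eqref{eq:area}.

The distribution $(-\Delta)^{1-s}w$ takes a value $O(\epsilon^{2(s-\kappa)})$ on a cut-off function of radius $\epsilon$ at $t_\alpha$. Since $s>\kappa$, it is a positive measure on all of $\C$. As $w$ vanishes at infinity, the Riesz decomposition theorem \cite[Chapter I]{Lan} gives a positive measure $\nu$ with $w=|t|^{-2s}*\nu$.

The function $k=|t|^{2-2s}/(1-s)^2$ satisfies $\partial\bar\partial k=|t|^{-2s}$ and $|\partial^2k|=\frac s{1-s}|t|^{-2s}$. By Lemma \ref{lem:chart}, the restriction of $N$ to our line has locally integrable second derivatives as a distribution. Both $\partial^2N$ and $\partial^2k*\nu$ have $\bar\partial$-derivative $\partial w$, and both vanish at infinity. They are therefore equal, and $|\partial^2N|\le\frac s{1-s}w$. By \eqref{eq:derN}, this is the proposition.
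\end{proof}

\subsection{The flow}

Define a real quadratic form and a time-dependent vector field on $M$ by
\[
S(v)=g(v,v)-\re g(v\circ v,z),\qquad \xi=-\frac14\grad\dot N-\frac{z}{2(1-s)^2}.
\]
The first term of $\xi$ is the field used in Moser's method for the K\"ahler forms of the $g_s$. Proposition \ref{prop:ineq} says that $0\le S\le2g$.

The definitions of $\Omega$, $S$ and $\xi$ also make sense on each stratum. We omit the roots which vanish on it, and use the flat coordinate $u_0$ and the potential $N=|u_0|^2$.

\begin{prop}\label{prop:flow}
The flow $\Phi_s$ of $\xi$ is a family of $W$-equivariant diffeomorphisms of $M$, defined for $0\le s<1$. It maps rays to rays, and $N$ is constant along its trajectories. It extends continuously to $V\setminus0$, and on each stratum it is the flow of the field $\xi$ of that stratum. A tangent vector $v$ to $M$ or to a stratum, carried by the flow, satisfies
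\begin{equation}\label{eq:strain}
\frac d{ds}\,g(v,v)=-\frac{S(v)}{1-s}.
\end{equation}
\end{prop}

\begin{proof}
Differentiating $\Hess N=2\re g$ in $s$ gives $\Hess\dot N(v,v)+dN(v\circ v)=2\dot g(v,v)$. The Lie derivative of $g(v,v)$ along $\xi$ is $-\frac12\Hess\dot N(v,v)-g(v,v)/(1-s)$. Adding $\dot g$ and using \eqref{eq:derN}, we obtain \eqref{eq:strain}. A dilation changes $\xi$ by a radial field, so rays go to rays.

Let $f$ be a real function depending on $s$, whose gradient $Z$ satisfies $ZN=kf$ for a constant $k$. Then $Z\dot N=k\dot f-\dot ZN$. So along a trajectory,
\begin{equation}\label{eq:along}
\frac{df}{ds}=\Big(1-\frac k4\Big)\dot f+\frac14\dot ZN-\frac{kf}{4(1-s)} .
\end{equation}
For $f=N$ the right side vanishes. In a chart, we apply \eqref{eq:along} to the real coordinates of $u_0$, with $k=2$, and to the $N_i$, with $k=4$. In both cases $Z$ and $\dot Z$ are holomorphic and $W_p$-invariant.

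In the first case, Lemma \ref{lem:fields} gives $\dot ZN=\dot Z|u_0|^2+O(\sum N_i)$. So $du_0/ds$ is continuous up to the stratum, where it agrees with \eqref{eq:along} for that stratum.

In the second case, $\dot Z$ vanishes on the fixed space of $W_i$. By invariance, its components other than the $i$th are $O(|\zeta_i|^2)$, and hence $O(N_i)$. So $dN_i/ds=O(N_i)$, again by Lemma \ref{lem:fields}. Thus no trajectory reaches a mirror, forwards or backwards in time. The two estimates also give the continuous extension.
\end{proof}

We will need the behaviour of $S$ near a stratum. Let $Z$ be a parallel field along the first factor of a chart. It is invariant, so $\alpha(Z)$ is divisible by $\alpha$ whenever $\alpha(p)=0$. Thus $Z\circ Z$ is holomorphic and invariant. By \eqref{eq:derN} and Lemma \ref{lem:fields}, we conclude:
\begin{itemize}
\item[(S)] $S(Z)$ is continuous in $(s,z)$ up to the stratum, where it equals the form $S$ of the stratum.
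\end{itemize}
In particular, $S\ge0$ on every stratum.

Using the lift of $\Phi_s$, we regard the metric of $X_s$ as a metric $d_s$ on $X$. It is the cone metric over a length metric $\angle_s$ on the unit sphere $\Sigma$ of $X$. By \eqref{eq:strain},
\begin{equation}\label{eq:bilip}
\frac{1-s'}{1-s}\,\angle_s\le\angle_{s'}\le\angle_s\qquad\text{for } s\le s',
\end{equation}
and the same holds for $d_s$.

\begin{lemma}\label{lem:collapse}
At almost every regular point of $\Sigma$, the Riemannian metric defining $\angle_s$ tends to $0$ as $s\to1$.
\end{lemma}

\begin{proof}
We may assume $n\ge2$. Since $g_1(\cdot,z)=0$, the form $\partial N=g(\cdot,z)/(1-s)$ is analytic at $s=1$. So is its value $(1-s)N$ on $z$, which is constant on $M$ at $s=1$.

We claim that this constant is positive. Otherwise $N$ has a finite limit at $s=1$, invariant under $\C^*$. On a generic line the functions $N$ are subharmonic, so the limit is bounded near the mirrors by the maximum principle. It is then bounded and subharmonic, and hence constant. This contradicts $g_1\ne0$.

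So $\ker\partial N$ remains transverse to $z$ at $s=1$, and $g_1$ is definite on it. On a compact subset of $M$, we get $|g(v\circ v,z)|=O(1-s)\,g(v,v)$ for $v\in\ker\partial N$. A tangent vector to a level set of $N$ has the form $v+i\lambda z$ with such a $v$ and with $\lambda$ real, and $S(v+i\lambda z)=S(v)+2\lambda^2g(z,z)$. Hence $S\geq g/2$ on these vectors, over any given compact set, once $s$ is close to $1$.

It remains to see that most trajectories spend most of their time in such sets. The form $g-S$ is trace-free, so the flow multiplies volumes by a constant. On the space of rays, identified with the round sphere of $V$, it therefore carries the probability measures
\[
\mu_s=\mathrm{const}\cdot N^{-n}\prod|\alpha|^{-2\kappa}\,d\mathrm{vol}
\]
to one another. By Lemma \ref{lem:chart}, the round sphere has bounded $g_s$-diameter, while $N\to\infty$. So $\max N/\min N\to1$ on it.

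The function $\prod|\alpha|^{-2\kappa}$ is integrable on the sphere for $\kappa\le1/c$. Indeed, near $p$ it is comparable to a product of functions on the $V_i$. These are homogeneous of degree $-2c_i\kappa\dim V_i>-2\dim V_i$, and are integrable on their own spheres by induction.

Thus the $\mu_s$ are dominated by a fixed integrable function, and the $\mu_s$-measure of the set where $S\geq g/2$ fails tends to $0$. By Fubini's theorem, along almost every trajectory this inequality holds for a set of times of infinite measure with respect to $ds/(1-s)$. Now apply \eqref{eq:strain}.
\end{proof}

By Fubini's theorem and dominated convergence, any smooth regular path in $\Sigma$ has arbitrarily small perturbations whose $\angle_s$-length tends to $0$. In particular, $\angle_s(x,y)\to0$ for all $x,y\in\Sigma$.

\subsection{Proof of Theorem \ref{thm:cat}}

We use the following theorem. It is due to Bowditch \cite{Bow} in the compact case. In general it is the generalized Hadamard--Cartan theorem of \cite[Chapter 9]{AKP}, together with the majorization statement through which it is proved there.

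\emph{Let $\Sigma$ be a complete, locally $\mathrm{CAT}(1)$ length space. Call a loop shrinkable if it is null-homotopic through loops whose lengths are bounded by a constant less than $2\pi$. A shrinkable loop is majorized by a convex spherical domain, and so is null-homotopic through loops no longer than itself. If all loops shorter than $2\pi$ are shrinkable, then $\Sigma$ is $\mathrm{CAT}(1)$.}

We prove by induction on $n$ that $X_s$ is $\mathrm{CAT}(0)$ for all $s\in[0,1)$. For $n=1$ it is the cone over $\R$. In general, the local fundamental group at $p$ injects into $\pi_1(M)$, as one sees by forgetting the mirrors which miss $p$. By Lemma \ref{lem:chart} and induction, $X_s$ is locally $\mathrm{CAT}(0)$ away from its apex. So every $(\Sigma,\angle_s)$ is locally $\mathrm{CAT}(1)$.

Fix $s_0$, and let $\gamma$ be a loop of $\angle_{s_0}$-length $\ell<2\pi$. Working in small $\mathrm{CAT}(1)$ balls, deform it to a smooth regular loop $\gamma_1$ through loops of length close to $\ell$. The regular part of $\Sigma$ is simply connected, so $\gamma_1$ has a smooth null-homotopy $(\gamma_t)$ there. Choose times $t_j$ such that each point moves along a path of $\angle_{s_0}$-length less than $1$ between $t_j$ and $t_{j+1}$. After a perturbation, the $\angle_s$-lengths of all the $\gamma_{t_j}$ tend to $0$.

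We can pass from $\gamma_{t_j}$ to $\gamma_{t_{j+1}}$ through loops made of an arc of each and two of these short paths. Hence $\gamma$ is shrinkable for $s$ close to $1$.

If $\gamma$ is shrinkable for some $s'>s_0$, it is null-homotopic through loops of $\angle_{s'}$-length at most $\ell$. By \eqref{eq:bilip}, it is then shrinkable for every $s\in[s_0,s']$ with $(1-s)/(1-s')<2\pi/\ell$. Finitely many such steps reach $s_0$. So $(\Sigma,\angle_{s_0})$ is $\mathrm{CAT}(1)$, and its cone is $\mathrm{CAT}(0)$.

Taking $s=0$ and forming products, we see that every $X_U$ is $\mathrm{CAT}(0)$. So is its isometrically embedded geodesic subspace $\calD_U$. By \eqref{eq:local} and the Cartan--Hadamard theorem, so is $\D$. \qed

\section{Flats in Deligne cones}\label{sec:flats}

\subsection{Flat planes}

In this subsection, $W$ is finite and irreducible of rank at least $2$.

\begin{theorem}\label{thm:plane}
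\leavevmode
\begin{enumerate}
\item Every flat plane through the apex of $\calD$ lies in a layer $\calL(y)$ with $y\ne0$.
\item There are no lines $\ell,\ell'$ through the apex of $\calD$ such that $\ell\subset\calL(y)$ for all $y\in\ell'$.
\end{enumerate}
\end{theorem}

The idea is that the flow shortens a real circle by about $s^2$. By Wirtinger's inequality, its barycentre then moves by about $s$, which is too fast for a real direction. We first establish the two estimates involved.

\begin{lemma}\label{lem:real}
\leavevmode
\begin{enumerate}
\item A non-constant geodesic arc in the unit sphere of $\calD$ loses at least $\epsilon s^2$ of its length under the flow, for some $\epsilon>0$ and all small $s$.
\item Let $x_k,y_k$ be bounded sequences in $X$ whose imaginary parts tend to $0$, and let $s_k\to0$. Then $d_0(x_k,y_k)-d_{s_k}(x_k,y_k)=o(s_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
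On a stratum, at $s=0$, we have
\begin{equation}\label{eq:S0}
S(v)=\frac2c\sum_{\alpha(z)\neq0}|\alpha(z)|^2\Big(\im\frac{\alpha(v)}{\alpha(z)}\Big)^2 .
\end{equation}
This vanishes when $z$ and $v$ are real.

(1) Pass to a subarc in one stratum. Up to radial scaling, it lies on a real line $z=p+tv$ which misses $0$. We choose $v$ generic in the plane of the arc. Up to a constant Hermitian form, the derivative of $g$ in $\kappa$ at $0$ is $-2\sum\log|\alpha(z)|\,|\alpha(\cdot)|^2$. So the derivative of $S(v)$ is a rational function of $t$ plus
\[
-2\sum\log|\alpha(z)|\,\big(\alpha(v)^2-\alpha(v\circ v)\alpha(z)\big).
\]

Let $q=p+t_0v$ be a point where a further root vanishes, and put $P=\sum_{\alpha(q)=0}P_\alpha$. The coefficient of $\log|t-t_0|$ is a rational function whose value at $t_0$ is
\[
-2\big(\langle Pv,v\rangle-|Pv|^2/c\big).
\]
This is not zero, because $0\le P<c$ and $Pv\ne0$. Logarithms with distinct singularities are independent modulo rational functions, so the derivative of $S(v)$ is not identically zero on the subarc. As $S\ge0$, it is positive at some point. By analyticity, $S\ge\epsilon's$ for all nearby complex $(z,v)$ in the stratum and all small $s$. Integrating \eqref{eq:strain} gives (1).

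(2) Choose regular paths $\gamma_k$ which realize $d_{s_k}(x_k,y_k)$ up to $o(s_k)$. By \eqref{eq:bilip} and the $\mathrm{CAT}(0)$ inequality, they approach the geodesics $[\re x_k,\re y_k]$, which have boundedly many pieces. After passing to a subsequence, their projections to $V$ converge to a real polygonal path $\gamma$, and the lengths of all subarcs converge. The same holds for $\Phi_s\gamma_k$ and its $g_s$-length, uniformly for $s\le s_k$.

Remove from $\gamma$ arcs of total length $\eta$ around its corners and its changes of stratum. By \eqref{eq:bilip}, these arcs contribute at most $(\eta+o(1))s_k$ to the loss of length. Cover the rest by charts. In a chart, convergence of lengths implies that the unit tangent vectors converge in measure to those of $\gamma$, which are real and tangent to the first factor. By (S), \eqref{eq:S0} and $0\le S\le2g$, the integral of $S$ along these parts tends to $0$. Since $\eta$ is arbitrary, \eqref{eq:strain} gives (2).
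\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Put $\langle x,y\rangle_s=(|x|^2+|y|^2-d_s(x,y)^2)/2$, where $|x|$ is the distance to the apex. Let $\gamma$ be the unit circle of any flat plane through the apex of $X$. Write its $d_s$-length as $2\pi(1-\delta)$, and suppose that $\delta>0$.

By Reshetnyak's theorem \cite[Chapter 9]{AKP}, $\gamma$ is majorized in $X_s$ by a convex plane domain. Apply Wirtinger's inequality to the boundary curve, whose speed is at most $1$. The image $b\in X$ of its mean value satisfies $\frac1{2\pi}\int d_s(b,\gamma)^2\le1-\delta$. Write $b=rm_s$ with $|m_s|=1$. Then
\begin{equation}\label{eq:bary}
\frac1{2\pi}\int\langle m_s,\gamma(t)\rangle_s\,dt\ \geq\ \frac{r^2+\delta}{2r}\ \geq\ \sqrt\delta .
\end{equation}
On the other hand, the $\mathrm{CAT}(0)$ inequality in $X_0$ gives, for every $m$,
\begin{equation}\label{eq:anti}
\langle m,\gamma(t)\rangle_0+\langle m,\gamma(t+\pi)\rangle_0\le0 .
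\end{equation}
On unit vectors the two products differ by at most $4s$. Hence $\delta\le16s^2$.

To prove (2), suppose that $\ell$ and $\ell'$ exist. The points of $X$ with real part in $\ell$ and imaginary part in $\ell'$ form a flat plane, since $(\re,\im)$ is $1$-Lipschitz. One quadrant of its unit circle projects to $x\cos t+iy\sin t$, with $x,y\in V_\R$ non-zero. The roots which are not orthogonal to $x$ span a $W$-invariant subspace, so some root has $\alpha(x)\alpha(y)\ne0$. By \eqref{eq:S0}, we get $\delta\ge\epsilon s$ for small $s$, a contradiction.

To prove (1), let the plane lie in $\calD$. Then $\sqrt\delta\ge\epsilon s$ by Lemma \ref{lem:real}(1). If $\im m_s$ tended to $0$ along a sequence $s\to0$, then Lemma \ref{lem:real}(2) and \eqref{eq:anti} would bound the left side of \eqref{eq:bary} by $o(s)$. So $|\im m_s|\ge\eta>0$ for small $s$. Moreover, by \eqref{eq:bary}, the left side of \eqref{eq:anti} at $m=m_s$ tends to $0$ in mean. Being Lipschitz in $t$, it tends to $0$ uniformly.

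Choose finitely many lines through the apex in the plane, which together meet every open face that the plane meets. Sum the left side of \eqref{eq:anti} over these lines. By (F), this sum attains its supremum $0$ on the set $\{|m|=1,\ |\im m|\ge\eta\}$. Let $m$ be a point where it does so, and put $y=\im m$.

For each chosen line $\ell$, the two Busemann functions of $\ell$ have sum zero at $m$. So $m$ lies on a line $\ell_1$ parallel to $\ell$. The retraction $\re$ does not increase either Busemann function, and their sum is non-negative. It therefore preserves both along $\ell_1$, and $\re\ell_1$ is a unit speed line parallel to $\ell$. It follows that $\im$ is constant on $\ell_1$, so that $\re\ell_1\subset\calL(y)$. A layer is a closed cone, so $\ell\subset\calL(y)$. Since it is a subcomplex, it contains the whole plane.
\end{proof}

Part (2) also holds in rank one, where the layer of a ray consists of two consecutive rays and determines it.

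\subsection{Cores and framings}

Let $U$ be any finite Coxeter group. Let $\Pi\subset\calD_U$ be the apex, or a line or flat plane through it, and let $\Fix(\Pi)\subset\B_U$ be its pointwise stabilizer. By Lemma \ref{lem:layer} and Theorem \ref{thm:cat},
\[
\calY(\Pi)=\{y:\Pi\subset\calL(y)\}
\]
is a convex subcomplex. If $y\in\calY(\Pi)$ has shadow $J$, then $\pi_J$ is affine on $\Pi$, being a projection of the product $\calL(y)$. It identifies the faces of $\calY(\Pi)$ containing $y$ with the faces of $\calY(\pi_J\Pi)$.

In particular, $y$ is interior to a maximal face exactly when $\calY(\pi_J\Pi)=\{0\}$. In that case $\pi_Jy'=0$ for every $y'\in\calY(\Pi)$, so $J$ is contained in the shadow of $y'$. Hence all maximal faces have the same shadow $J$. For each irreducible factor $J_k$ of $J$, the flat $\ell_k=\pi_{J_k}\Pi$ is not a point, and by Theorem \ref{thm:plane}(1) it is not a plane. So it is a line. We call the pairs $(J_k,\ell_k)$ the \emph{cores} of $\Pi$.

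By (G1), we can choose for each core a residue $q_k\subset\B_{J_k}$ with stabilizer $\Fix(\ell_k)$. A \emph{framing} of $\Pi$ is a chamber $f$ which contains a maximal face of $\calY(\Pi)$, and which satisfies $\pi_{J_k}f\in q_k$ for all $k$.

\begin{lemma}\label{lem:framing}
The framings of $\Pi$ form a residue with stabilizer $\Fix(\Pi)$.
\end{lemma}

\begin{proof}
We first show, by induction on the rank, that the framings form a connected subset of a single $\Fix(\Pi)$-orbit. We may assume that $U$ is irreducible. The claim is clear if $\Pi$ or $\calY(\Pi)$ is the apex. Otherwise $\calY(\Pi)\setminus0$ is connected, by convexity and Theorem \ref{thm:plane}(2).

Let $y\in\calY(\Pi)\setminus0$ have shadow $J'$. The framings whose maximal face contains $y$ correspond to the framings of $\pi_{J'}\Pi$. By Lemma \ref{lem:layer}(1), the group $\Fix(\Pi)\cap\Stab(y)$ corresponds to $\Fix(\pi_{J'}\Pi)$. The claim therefore holds for each of these sets of framings, and by connectedness it holds for their union.

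Every maximal face carries a framing, and the framings it carries form a full orbit of its stabilizer in $\Fix(\Pi)$. So the framings form a full orbit $\Fix(\Pi)f$. Since this orbit is connected, $f^{-1}\Fix(\Pi)f$ is generated by the standard generators which it contains.
\end{proof}

\section{Periodic half-planes}\label{sec:half}

We return to an arbitrary Artin--Tits group. Let $\calH\subset\D$ be an open flat half-plane, drawn as the upper half-plane, on which $\beta\in\B$ acts by a non-trivial horizontal translation.

\begin{theorem}\label{thm:half}
For each $r$, the horizontal segments of length $r$ which lie high enough in $\calH$ have bounded size.
\end{theorem}

In this section, the words \emph{bounded} and \emph{near} refer to constants which may depend on $\calH$, $\beta$ and $r$, but not on the location in $\calH$.

\subsection{Transport of framings}

The open cells of $\D$ cut $\calH$ into a locally finite complex of convex \emph{regions}, \emph{edges} and \emph{vertices}. For $x\in\calH$ with shadow $U$, project the tangent plane of $\calH$ to the second factor of \eqref{eq:local}. This gives a flat $\Pi_x\subset\calD_U$. The group $G(x)=\Fix(\Pi_x)\subset\Stab(x)$ consists of the elements which fix a neighbourhood of $x$ in $\calH$. Let $\bar G(x)$ be its image in $W$.

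A core $(J_k,\ell_k)$ at $x$ determines a straight line through $x$, along which the projection to $\calD_{J_k}$ vanishes. Let $x'$ be close to $x$, with shadow $U'$, and let $y$ be interior to a maximal face of $\calY(\Pi_x)$. Then $\pi_{U'}y$ lies in $\calY(\Pi_{x'})$, and its shadow is $\prod(J_k\cap U')$. If $x'$ is on the $k$th line, then $J_k\subset U'$ and $\Pi_{x'}$ projects to $\ell_k$. If not, then $\Pi_{x'}$ projects to the apex of $\calD_{J_k\cap U'}$.

So the cores at $x'$ are exactly those cores at $x$ whose lines pass through $x'$. Each core therefore persists along a complete straight line of $\calH$. We call this line, together with its core, a \emph{wall}. A horizontal line meets boundedly many cells per period, so the non-horizontal walls fall into finitely many free $\langle\beta\rangle$-orbits. Choose one residue $q$ for each wall, and make these choices $\beta$-equivariantly for the non-horizontal walls.

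Let $\calF(x)\subset R(x)$ be the residue of framings of $\Pi_x$. Its stabilizer is $G(x)$, it depends only on the cell of $x$, and it equals $R(x)$ on a region. For $x'$ close to $x$, the description of $\pi_{U'}y$ above shows that the retraction $R(x)\to R(x')$ restricts to an isomorphism from $\calF(x)$ onto a subresidue of $\calF(x')$.

If $x$ lies on a non-horizontal edge, this map moves chambers a bounded distance in $\B$. This follows from Lemma \ref{lem:layer}(3), because each $q_k$ stays a bounded distance from the residues of $\ell_k$, and there are finitely many orbits of walls.

We \emph{transport} a framing along a polygonal path by using these embeddings when the path enters a larger cell, and the retractions onto their images when it enters a smaller one. The image of the transport is a residue. Its shadow $U'$ is the intersection of the groups $\bar G$ along the path, and transport preserves $\pi_{U'}$.

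\begin{lemma}\label{lem:halfdisc}
Transport along a small closed half-circle around a point $x$ agrees with transport along its diameter. In particular, the intersection of the groups $\bar G$ along the half-circle is $\bar G(x)$.
\end{lemma}

\begin{proof}
Fix $f\in\calF(x)$. All the residues met along the half-circle contain the image of $f$, so each retraction acts on the current image as an intersection. The final image is thus the orbit of the image of $f$ under the intersection of the groups $G$. An element of this intersection fixes a sector at $x$ of angle greater than $\pi$. Its fixed set is convex, so it lies in $G(x)$. The two transports thus have the same image, and both preserve $\pi_{\bar G(x)}$, which is injective on it.
\end{proof}

\subsection{Bands}

For a parabolic subgroup $U'\subset W$, the set
\[
O(U')=\{x\in\calH:U'\subset\bar G(x)\}
\]
is an open union of cells. By Lemma \ref{lem:halfdisc}, it has no angle greater than $\pi$ at a point outside it. So its components are convex.

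If $O(U')$ contains a horizontal segment of $n+2$ periods, it contains the whole horizontal line. To see this, let $U_k$ be the intersection of the groups $\bar G$ on $[x,\beta^kx]$. For reasons of rank, $U_k=U_{k+1}$ for some $1\le k\le n+1$. Since $U_{k+1}=U_k\cap\bar\beta U_k\bar\beta^{-1}$, the group $U_k$ is normalized by $\bar\beta$.

The intersection of the groups $\bar G$ above height $t$ increases with $t$, and so is eventually a constant $U$. After shrinking $\calH$, we have $O(U)=\calH$. A \emph{band} is a pair consisting of a parabolic subgroup $U_B\supsetneq U$ and a component $B$ of $O(U_B)$ which contains an upward ray.

By the last two paragraphs, a band has horizontal width at most $n+2$ periods. So it has a unique direction, and the slopes of its left and right sides tend to that direction. Any finite set of bands meets every high horizontal line, so there are finitely many $\langle\beta\rangle$-orbits of bands. List their directions as $\omega_1,\dots,\omega_m$, from left to right. They divide the upward directions into open intervals, which we call the \emph{gaps} $0,\dots,m$.

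Let $x$ be a point of a region which is not collinear with any edge, and let $\omega$ be an upward direction. As $t$ grows, the images of the transport from $x+t\omega$ to $x$ decrease, and they stabilize at a residue $Z(x,\omega)\subset R(x)$. Either its shadow is $U$, or the ray lies in a band whose group is that shadow. By Lemma \ref{lem:halfdisc},
\begin{equation}\label{eq:semi}
Z(x,\omega')\subset Z(x,\omega)\quad\text{for $\omega'$ close to $\omega$.}
\end{equation}
So $Z(x,\omega)$ is a constant residue $Z_j(x)$, with shadow $U$, for $\omega$ in gap $j$. By moving $x$, with $\omega$ parallel to no edge, we see in the same way that $Z_j(x)$ depends only on the region of $x$.

Given $\phi\in\B_U$, let $f_j(x)$ be the chamber of $Z_j(x)$ with $\pi_Uf_j(x)=\phi$. Our aim is to choose $\phi$ so that these chambers are near one another. The definition gives:
\begin{itemize}
\item[(T)] If a direction in gap $j$ crosses an edge $e$ from a region $x$ to a region $x'$, then $f_j(x)$ is the transport of $f_j(x')$ across $e$. In particular, it lies in the image of $\calF(e)$.
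\end{itemize}
It follows that $\pi_{U'}f_j$ is constant on each component of $O(U')$.

Let $B$ be a band of direction $\omega_k$, and let $e$ be a high edge on its left side. The residue $\pi_{U_B}\calF(e)$ has shadow $U_B\cap\bar G(e)$. This is a proper subgroup of $U_B$. It is the group of a band $B'\supset B$, or else it is $U$, in which case we put $B'=\calH$.

By (T), for every $j<k$ the chamber $\pi_{U_B}f_j$ lies in $\pi_{U_B}\calF(e)$. It is therefore determined by $\pi_{U_{B'}}f_j$. By induction on the rank of $U_B$, it does not depend on $j<k$, and we call it $f_B^l$. The right side gives $f_B^r=\pi_{U_B}f_j$ for $j\geq k$ in the same way. Define the \emph{twist} of $B$ by
\[
\tw_B(\phi)=\dist(f_B^l,f_B^r),
\]
and put $\tw_\calH=0$. Only non-horizontal edges enter the recursion, so twists are $\beta$-equivariant. The recursion also shows that
\begin{equation}\label{eq:twist}
\begin{gathered}
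\tw_B\text{ is bounded if and only if}\\
\tw_{B'}\text{ and }\dist\big(f_B^r,\pi_{U_B}\calF(e)\big)\text{ are both bounded.}
\end{gathered}
\end{equation}
There is a symmetric statement for the right side. Up to a factor $2$, the twist is the distance from $f_B^r$ to the residue $\pi_{U_B}Z_{k-1}$. So Lemma \ref{lem:helly} applies to all the conditions in \eqref{eq:twist}.

\begin{prop}\label{prop:twist}
Fix $r$. For every high enough ball of radius $r$ in $\calH$, there is $\phi\in\B_U$ for which all the bands meeting the ball have bounded twist.
\end{prop}

\begin{proof}
The ball meets boundedly many bands. By Lemma \ref{lem:helly}, it suffices to treat two of them, say $B_1$ and $B_2$, with directions $\omega_j$ and $\omega_k$, where $j\le k$. We argue for all $r$ at once, by induction on $k-j$ and then on the sum of the ranks of the two groups. If $j=k$, there are finitely many orbits of such pairs, and the claim follows from equivariance.

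We will use the following consequence of \eqref{eq:semi}. Both $f_{i-1}(x)$ and $f_i(x)$ lie in $Z(x,\omega_i)$. Therefore
\begin{equation}\label{eq:step}
\dist(f_{i-1}(x),f_i(x))\text{ is zero, or is the twist of a band of direction $\omega_i$ through $x$.}
\end{equation}

Let $j<k$. The left side of $B_1$ crosses the right side of $B_2$ at a vertex $v$ near the ball. Let $e_1$ and $e_2$ be the edges of these two sides which leave $v$ upwards. They lie on the boundary of $B_1\cap B_2$. Choose a generic point $x\in B_1\cap B_2$.

Let $U^*$ be the smallest parabolic subgroup containing $U_{B_1}$ and $U_{B_2}$. Then $B_1\cap B_2\subset O(U^*)$. Consider three residues of $\B_{U^*}$:
\[
R_1=\pi_{U^*}\calF(e_1),\qquad R_2=\pi_{U^*}\calF(e_2),\qquad Z=\pi_{U^*}Z_j(x).
\]
The first two meet, since both contain $\pi_{U^*}\calF(v)$. By (T), for every $\phi$ we have $\pi_{U^*}f_{j-1}(x)\in R_1$ and $\pi_{U^*}f_k(x)\in R_2$.

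By induction and \eqref{eq:step}, one choice of $\phi$ puts $f_j(x)$ near $f_{j-1}(x)$. Another choice, good for the directions $\omega_{j+1},\dots,\omega_k$, puts it near $f_k(x)$. So $Z$ passes near both $R_1$ and $R_2$. Lemma \ref{lem:helly} now gives a $\phi$ for which $\pi_{U^*}f_j(x)$ is near both $R_1$ and $R_2$. Projecting further, we see that this $\phi$ satisfies
\begin{itemize}
\item[(a)] $f^r_{B_1}$ is near $\pi_{U_{B_1}}\calF(e_1)$;
\item[(b)] $f^l_{B_2}$ is near $\pi_{U_{B_2}}\calF(e_2)$.
\end{itemize}

Let $B_1'$ and $B_2'$ be the larger bands determined by $e_1$ and $e_2$, and consider also the conditions
\begin{itemize}
\item[(c)] $\tw_{B_1'}$ and $\tw_{B_2'}$ are bounded.
\end{itemize}
By \eqref{eq:twist} and induction on the ranks, the pair $(B_1,B_2')$ provides a solution of (a) and (c). The pair $(B_1',B_2)$ provides a solution of (b) and (c). By Lemma \ref{lem:helly}, all the conditions have a common solution. By \eqref{eq:twist}, it bounds the twists of $B_1$ and $B_2$.
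\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half}]
The residue of a point contains the residues of all nearby points. So it suffices to treat a slightly longer segment at a generic height. It crosses boundedly many regions and edges. By Proposition \ref{prop:twist} and \eqref{eq:step}, we can choose $\phi$ such that $f_0(x)$ is near $f_m(x)$ in each of these regions.

Let $e$ be one of the edges, with the region $x$ on its left and the region $x'$ on its right. Apply (T) to nearly horizontal directions in the gaps $m$ and $0$. We find that $f_m(x)$ is the transport of $f_m(x')$, and that $f_0(x')$ lies in the image of $\calF(e)$. So the retraction onto this image moves $f_m(x')$ a bounded distance, and $f_m(x)$ is near $f_m(x')$. The chambers $f_m(x)\in R(x)$ along the segment thus form a set of bounded diameter.
\end{proof}

\section{Effective geometry}\label{sec:effective}

The group $\B$ is fixed, so finitely many constants may be built into our algorithms. In this section, \emph{bounded} and \emph{near} refer to computable functions of the stated data. We use the decidability of the first-order theory of the real algebraic numbers without further comment.

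\subsection{Computing geodesics}

\begin{prop}\label{prop:compute}
Let $W$ be finite and irreducible. The distance in $X_s$ between two points of $\tilde M$ can be computed to any precision, uniformly in $s\in[0,1)$.
\end{prop}

\begin{proof}
A point of $\tilde M$ is specified by a path from a base point. The matrix $F$ and its monodromy are obtained from a linear differential equation with computable coefficients. The form $g$ spans the one-dimensional solution space of a computable linear system; we normalize it by its trace at the base point. The flow, which is known to be complete, and the charts of Lemma \ref{lem:chart} are given by differential equations and by power series with geometric majorants. Finitely many charts suffice up to dilation. All these objects are therefore computable.

It is enough to compute $\min(\angle_s,\pi)$. Enumerating paths gives upper bounds which converge to it. For lower bounds, we use induction on the rank, the case of rank one being clear. By induction and the product charts, we can compute the distance between two points which are joined by a short enough path.

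In a $\mathrm{CAT}(1)$ space, consider a chain $x_0,\dots,x_k$ of total length less than $\pi$. The distances between $x_i$ and $x_{i+1}$, and between $x_i$ and $x_{i+2}$, bound the angles of the chain from below. When these bounds are close to $\pi$, spherical comparison gives an explicit lower bound for the distance from $x_0$ to $x_k$. This bound tends to the length of the chain as the angles tend to $\pi$. If $\angle_s(x,y)<\pi$, the geodesic from $x$ to $y$ can be approximated by such chains of regular points. Enumerating chains thus gives lower bounds which converge to $\angle_s(x,y)$.

Run this enumeration for all rational $s'\in(s,1)$ as well. By \eqref{eq:bilip}, the results are still lower bounds for $\angle_s(x,y)$. If $\angle_s(x,y)\ge\pi$, their supremum is $\pi$, because $\angle_{s'}(x,y)$ decreases continuously to $0$.
\end{proof}

Since the flow is computable and $d_s\le d_0$, we can also compute $d_s$ between algebraic points of $\calD$. For $s=0$, formula \eqref{eq:itin} leaves only finitely many algebraic candidates for the distance, so we can compute it exactly.

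\begin{corollary}\label{cor:geod}
Given $a\in\B$, one can compute the semialgebraic function $d(x,ay)$ on $K\times K$, and a finite set of chambers which covers all geodesics from $K$ to $aK$. In particular, the word problem in $\B$ is solvable.
\end{corollary}

\begin{proof}
Let $x$ and $y$ be algebraic points. Enumerate the broken lines from $x$ to $ay$ with algebraic corners, together with derivations showing that their chamber changes multiply to $a$. By \eqref{eq:local} and the remark above, we can test whether such a line is a local geodesic. By Theorem \ref{thm:cat}, this search finds the geodesic.

Only finitely many itineraries are needed in \eqref{eq:itin}. Partition $K\times K$ into semialgebraic sets on which the relative order of their functions $\lambda_\tau$ is constant, and compute the geodesic at one algebraic point of each set. Its itinerary achieves the minimum on the whole set, and its chambers carry the corresponding geodesics. Finally, $a=1$ if and only if $d(x,ax)=0$ for a point with $T(x)=\emptyset$.
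\end{proof}

\begin{corollary}\label{cor:one}
Let $U$ be irreducible of rank at least $2$. Let $\ell$ be a line through the apex of $\calD_U$, of size at most $L$. If there is another line parallel to $\ell$, then there is one whose size is bounded in terms of $L$.
\end{corollary}

\begin{proof}
We may assume that the unit vectors of $\ell$ are $x$ and $ay$, with $x,y\in C$ and $|a|\le2L$. Another parallel line exists if and only if they are joined by a path of length $\pi$ in the unit sphere of $\calD$. Only finitely many itineraries can occur for such a path, and each is possible on a semialgebraic set of pairs $(x,y)$. As in the last proof, it suffices to decide existence for algebraic $x$ and $y$, and to find a path when there is one. If there is one, enumeration finds it. We must certify its absence otherwise.

If there is none, then $\angle_0(x,ay)>\pi$ in $\Sigma$. For otherwise $\ell$ has a non-real parallel in $X$. The end of the proof of Theorem \ref{thm:plane} then places $\ell$ in a layer $\calD_J\times V_\R^J$ with $J\neq U$, and this product contains another parallel line. So $\angle_s(x,ay)>\pi$ for small $s$, by \eqref{eq:bilip}.

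For each itinerary $\tau$ which allows a path of length $\pi$ from $x$ to $y$ in the unit sphere of $C$, fix such a path, and fix a non-constant geodesic arc $[x_\tau,y_\tau]$ in it. Put
\[
\eta(s)=\min_\tau\big(\angle_0(x_\tau,y_\tau)-\angle_s(x_\tau,y_\tau)\big).
\]
This number is computable, and it is positive for $s>0$ by Lemma \ref{lem:real}(1). If $a$ realizes one of these itineraries, then $\angle_s(x,ay)\le\pi-\eta(s)$ for all $s$. So a rational $s$ with $\min(\angle_s(x,ay),\pi)>\pi-\eta(s)$ is the required certificate.
\end{proof}

\subsection{Intersections of residues}

\begin{lemma}\label{lem:cosets}
Let $R_1,\dots,R_m$ be residues of $\B$.
\begin{enumerate}
\item One can compute a residue $Z\subset R_1$ with stabilizer $\bigcap\Stab(R_k)$. Given residues $R_1',\dots,R_m'$, one can decide whether some $a$ satisfies $aR_k'=R_k$ for all $k$, and find it.
\item The residue $Z$ can be chosen so that the chambers within $L$ of all the $R_k$ are near $Z$, with a bound depending only on $L$ and $m$.
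\item Given $\beta,\beta'\in\B$ and a spherical $T$, one can decide whether $\beta$ and $\beta'$ are conjugate by an element of $\B_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For each spherical $T$, fix an algebraic point of $K$ with $T(x)=T$. This assigns a point of $\D$ to each residue, equivariantly. Compute the geodesics which join the points of $R_1,\dots,R_m$ in turn and return to the first. They give a longer sequence of residues, any two consecutive terms of which are nested. By uniqueness of geodesics, an element carries one original sequence to another if and only if it does so for the longer sequences. We impose these conditions one at a time. After a translation, each step intersects two cosets of parabolic subgroups inside a single spherical group. So (G1) and (G2) apply.

(2) If $a$ is within $L$ of all the $R_k$, the tuple $(a^{-1}R_k)$ belongs to a finite list. It determines $a$ up to left multiplication by $\Stab(Z)$. By (1), we can find which tuples of the list are translates of one another, together with translating elements. This gives the bound.

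(3) The groups $P_k=\bigcap_{j=0}^{k}\beta^j\B_T\beta^{-j}$ are parabolic. For reasons of rank, they stabilize by $k=n+1$ at a group $P$ normalized by $\beta$. If $a\in\B_T$ and $a\beta'a^{-1}=\beta$, then $a\beta'^j\B_T=\beta^j\B_T$ for $0\le j\le n+1$. By (1), we can compute the set of solutions of these last equations. It is empty, or it is a coset $Pa_0$.

We are thus reduced to conjugation by $P$, and we may assume that $P=\B_{T'}$ and $\beta'\in P\beta$. The action of the normalizer of $P$ on the target of $\pi_{W_{T'}}$ gives a homomorphism to the extension of $P$ by its diagram automorphisms. It is the identity on $P$, and so it is injective on $P\beta$. The question therefore lifts to two elements of degree one in a group $P\rtimes\Z$. Such elements are conjugate if and only if they are conjugate by $P$, and (G3) applies.
\end{proof}

\subsection{Parallel lines}

\begin{prop}\label{prop:parallel}
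\leavevmode
\begin{enumerate}
\item Let $\ell$ be a line through the apex of $\calD_U$. Every line parallel to $\ell$ has size bounded in terms of the size of $\ell$.
\item Let $\gamma$ be a segment of a boundary line of a flat strip in $\D$ or $\calD_U$, with its endpoints interior to cells of that line. The sufficiently close parallel segments $\gamma'$ in the strip have size bounded in terms of the size of $\gamma$ and its number of cells.
\end{enumerate}
\end{prop}

\begin{proof}
We first deduce (2) from (1) for the shadows of the points of $\gamma$. Let $x_1,\dots,x_m$ be the points where $\gamma$ changes cell. In the conical neighbourhood of $x_j$, the segment $\gamma'$ follows a line parallel to the tangent line of $\gamma$. By (1), this part $\gamma_j'$ of $\gamma'$ has bounded size. Between $x_j$ and $x_{j+1}$, the two segments have constant residues $R'\subset R$, and $R'$ occurs in both $\gamma_j'$ and $\gamma_{j+1}'$.

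Suppose that a chamber $a$ is near all the residues of $\gamma_1',\dots,\gamma_j'$, and let $b$ be near all those of $\gamma_{j+1}'$. Apply Lemma \ref{lem:cosets}(2) to the residues of $\gamma$ up to and including $R$, and then to the residues of $\gamma$ around $x_{j+1}$. We obtain residues $Z^-,Z^+\subset R$. They pass near each other, because $\gamma$ has bounded size. Also $a$ is near $Z^-$ and $R'$, and $b$ is near $Z^+$ and $R'$. By Lemma \ref{lem:helly}, some chamber $f$ is near all three of $Z^-$, $Z^+$ and $R'$.

By Lemma \ref{lem:cosets}(2), $f$ is near $pa$ for some $p\in\Stab(Z^-)\cap\Stab(R')$. A parallel to a given line is determined by any one of its points. Using this at $x_j,\dots,x_1$ in turn, we see that $p$ fixes $\gamma_j',\dots,\gamma_1'$. So $f$ is near all their residues. In the same way, it is near those of $\gamma_{j+1}'$. Induction on $j$ proves (2).

We now prove (1) by induction on the rank. We may assume that $U$ is irreducible of rank at least $2$. Let $\ell'\ne\ell$ be parallel to $\ell$. Corollary \ref{cor:one} gives a parallel line $\ell_1\neq\ell$ of bounded size.

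Suppose first that the strip between $\ell_1$ and $\ell'$ avoids the apex. Its regions have boundedly many sides, and any two of them are joined by a segment crossing boundedly many others. So the strip has boundedly many cells. Sweep it by parallel lines. The set of residues changes boundedly often, and at each change the size is controlled by (2), which only involves shadows of lower rank. So $\ell'$ has bounded size.

If the strip contains the apex, the cone on it is a flat plane. By Theorem \ref{thm:plane}, this plane lies in a layer $\calD_J\times V_\R^J$ with $J\ne U$. Then $\pi_J\ell'$ is a point or a line parallel to $\pi_J\ell$, and the size of $\pi_J\ell$ is at most that of $\ell$. By induction and Lemma \ref{lem:layer}(3), the line $\ell'$ has bounded size.
\end{proof}

\section{The conjugacy problem}\label{sec:conj}

\subsection{Positions}

Let $\beta\in\B$, and let $C(\beta)$ be its centralizer. The set $\Min(\beta)\subset\D$ of points of least displacement is non-empty \cite{Bri} and convex. Either it is the fixed set of $\beta$, or it is a product $Y\times\R$ made of parallel axes \cite[II.6]{BH}.

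Let $x\in\Min(\beta)$, and write $R(x)=a\B_T$. The \emph{position} of $\beta$ at $x$ is the pair consisting of $T$ and the class of $a^{-1}\beta a$ under conjugation by $\B_T$. Let $\|x\|$ be the least length of an element of this class. Two points give the same position if and only if their residues lie in the same $C(\beta)$-orbit.

Conjugate elements have the same positions, and two elements with a common position are conjugate. So the set of positions is a complete conjugacy invariant.

\begin{lemma}\label{lem:norm}
If $\beta$ fixes $x$, then $\|x\|\le|\beta|$. In general, $\|x\|$ is computably bounded in terms of $|\beta|$ and the size of $\{x,\beta x,\dots,\beta^{n+2}x\}$.
\end{lemma}

\begin{proof}
Let $a$ be near the residues $\beta^jR(x)$ for $0\le j\le n+2$. Apply Lemma \ref{lem:cosets}(2) to those with $j\ge1$. We get a residue $Z$ whose stabilizer $P$ is normalized by $\beta$ and fixes $x$. Both $a$ and $\beta a$ are near $Z$. Since $Z$ and $\beta Z$ are $P$-orbits, every chamber of $\beta Z$ is near $Z$, and every chamber of $Z$ is near $R(x)$.

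Let $U$ be the shadow of $Z$, and choose $b\in Z$ with $\pi_U(b)=\pi_U(1)$. Since $\bar\beta$ normalizes $U$, we have $\pi_U(\beta b)=\pi_U(\beta)$. This chamber is within $|\beta|$ of $\pi_U(b)$. As $\pi_U$ is isometric on $Z$, the distance from $b$ to $\beta b$ is at most $|\beta|$ plus a bounded error. Replacing $b$ by a nearby chamber of $R(x)$ gives the result. If $\beta$ fixes $x$, then $Z=R(x)$ and there is no error.
\end{proof}

\begin{lemma}\label{lem:adjacent}
Let $x,x'\in\Min(\beta)$ have nested residues. Then $\|x'\|$ is computably bounded in terms of $\|x\|$.
\end{lemma}

\begin{proof}
After a conjugation, we may assume that $x\in K$ and $|\beta|=\|x\|$. The claim is clear if $R(x)\subset R(x')$, and it follows from Lemma \ref{lem:norm} if $\beta$ has a fixed point. So suppose that $R(x')\subset R(x)$ and that $\beta$ has axes.

Chambers are convex, being $1$-Lipschitz retracts of $\D$, and the distance to a fixed set is convex. The segment $[x,x']$ therefore lies in a chamber and is fixed by $\Stab(x')$. In the Davis complex, a geodesic which runs in a wall stays in it. So the residue is $R(x')$ at all points of this segment close to $x$, other than $x$. We may thus take $x'$ as close to $x$ as we like.

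Corollary \ref{cor:geod} bounds the size of the axis through $x$ over $n+4$ periods. Proposition \ref{prop:parallel}(2) then bounds the size of $[x',\beta^{n+2}x']$, and we apply Lemma \ref{lem:norm}.
\end{proof}

\begin{theorem}\label{thm:finite}
Every $\beta\in\B$ has finitely many positions. In particular, $C(\beta)$ acts cocompactly on $\Min(\beta)$.
\end{theorem}

\begin{proof}
There are finitely many positions with a given value of $\|x\|$. If $\beta$ has a fixed point, we are done by Lemma \ref{lem:norm}. So suppose that it has axes.

Along a geodesic of bounded length, the residue changes boundedly often, and consecutive residues are nested. By Lemma \ref{lem:adjacent}, a bounded subset of $\Min(\beta)$ gives only finitely many positions. The points with a given residue lie in a compact set. By (F), the distance between two $C(\beta)$-orbits is attained. Hence $\Min(\beta)/C(\beta)$ is a proper geodesic space.

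Suppose that there are infinitely many positions. Then the quotient is unbounded, and so it contains a geodesic ray. Lifting the integer points of this ray one after another, we obtain a ray $\rho$ in $\Min(\beta)$ with
\[
d\big(\rho(t),C(\beta)\rho(0)\big)=t .
\]
Each position occurs along $\rho$ only for a bounded set of times, so $\|\rho(t)\|\to\infty$.

Since $\beta\in C(\beta)$, the ray is not contained in an axis. The axes through it therefore fill a flat half-plane, in which its height tends to infinity. By Theorem \ref{thm:half} and Lemma \ref{lem:norm}, the numbers $\|\rho(t)\|$ are bounded. This is a contradiction.
\end{proof}

\subsection{The algorithm}

\begin{theorem}\label{thm:main}
In every Artin--Tits group of finite rank, the set of positions of an element is computable. Consequently, the conjugacy problem is solvable.
\end{theorem}

\begin{proof}
A point $x$ lies in $\Min(\beta')$ if and only if $d(x,\beta'^2x)=2d(x,\beta'x)$. By Corollary \ref{cor:geod}, we can therefore decide whether a pair $(T,\beta')$ is \emph{admissible}, meaning that some $x\in K$ with $T(x)=T$ lies in $\Min(\beta')$. The positions of $\beta$ are the classes of the admissible pairs in which $\beta'$ is conjugate to $\beta$. By Lemma \ref{lem:cosets}(3), we can decide whether two pairs define the same position.

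Enumerate the conjugates of $\beta$ until an admissible pair appears, and start a list with it. For each pair $(T,\beta')$ on the list, consider the admissible pairs of the following two kinds:
\begin{itemize}
\item pairs $(T',\beta')$ with $T'\supset T$;
\item pairs $(T',\beta'')$ with $T'\subset T$, where $\beta''$ is conjugate to $\beta'$ by $\B_T$, and $|\beta''|$ is at most the bound which Lemma \ref{lem:adjacent} assigns to $|\beta'|$.
\end{itemize}
These pairs form a finite computable set. Add to the list those which define new positions, and repeat.

By Theorem \ref{thm:finite}, the process stops. By Lemma \ref{lem:adjacent}, the final list is closed under passing between points of $\Min(\beta)$ with nested residues. Since $\Min(\beta)$ is convex, the list contains every position of $\beta$. Two elements are conjugate if and only if their lists share a position, and this is decidable by Lemma \ref{lem:cosets}(3).
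\end{proof}

\end{document}
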